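\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Open Problem}

\title{Avoiding repetitions in $K_t$-minor-free graphs takes $2^{\Theta(t)}$ colors, whatever the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that $2^{\Theta(t)}$ colors are necessary and sufficient to color every $K_t$-minor-free graph so that no path reads a $k$-th power, uniformly in $k\ge2$. More precisely, $16^t\,t^{O(1)}$ colors suffice to avoid squares, while for every $k$ some graphs of treewidth $d$ need more than $2^{(d-6)/12}$ colors to avoid $k$-th powers. In particular, the rhythm threshold of Alon and Grytczuk is exponential in the treewidth, and the threshold of a minor-closed class can be exponentially larger than its chromatic number.
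\end{abstract}

\section{Introduction}

A \emph{$k$-th power} is a word $u^k$ made of $k$ consecutive copies of a nonempty word $u$, and a \emph{square} is a second power. For instance, \textbf{murmur} is a square and \textbf{hahaha} is a third power. Thue found an infinite word over three letters in which no square occurs \cite{Thue06}.

Alon, Grytczuk, Ha{\l}uszczak and Riordan carried this problem over to graphs \cite{AGHR} (see \cite{Wood} for a survey). Let $\pi_k(G)$ be the least number of colors in a vertex coloring of $G$ such that the colors along a path never form a $k$-th power. Then $\pi(G)=\pi_2(G)$ is the \emph{nonrepetitive chromatic number}, and $\pi_k(G)\le\pi(G)$ for all $k\ge2$.

K\"undgen and Pelsmajer proved that $\pi(G)\le4^d$ for graphs of treewidth $d$ \cite{KP}, and Bar\'at and Varj\'u independently obtained an exponential bound \cite{BV}. The lower bound recorded in \cite{Wood} is $\binom{d+2}{2}$, which comes from star colorings \cite{ACKKR}. Dujmovi\'c, Esperet, Joret, Walczak and Wood showed that $\pi$ is bounded on planar graphs and, more generally, on $K_t$-minor-free graphs \cite{DEJWW}. Their bound is exponential in the constants of the graph minor structure theorem. These constants are now known to be polynomial \cite{GSW}, which gives $2^{t^{O(1)}}$.

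Two relaxations have been studied in order to use fewer colors. The first is to subdivide the edges. Three colors are then enough \cite{PZ}, and Rosenfeld showed that a logarithmic number of division vertices per edge suffices \cite{Rosenfeld}. The second is to keep the graph and raise the exponent. Alon and Grytczuk defined the \emph{rhythm threshold} of a class $\mathcal F$ as
$$\theta(\mathcal F)=\min_{k\ge2}\ \sup_{G\in\mathcal F}\pi_k(G)\,,$$
and proved that it is at most $\Delta+1$ for the graphs of maximum degree $\Delta$ \cite{AG}, although squares require nearly $\Delta^2$ colors \cite{AGHR}. It has been suggested that the threshold of a minor-closed class is likewise given by its chromatic number (see \cite{Grytczuk}). For treewidth $d$ this predicts $d+1$ colors, the number needed to avoid long monochromatic paths. We are thus left with the following questions.

\begin{question}[see \cite{AG,Grytczuk,Wood}]
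How fast does $\pi$ grow with the treewidth, or with the size of an excluded clique minor? Does a large exponent bring the number of colors down to the chromatic number?
\end{question}

We answer both. For every $k$, there are graphs of treewidth at most $d$ with $\pi_k(G)>2^{(d-6)/12}$, and the value $d+1$ already fails for $d\ge14$ (Theorem~\ref{lower}). Conversely, $K_t$-minor-free graphs satisfy $\pi(G)\le16^t\,t^{O(1)}$ (Theorem~\ref{upper}). Together, these results give
$$2^{(t-8)/12}<\max\{\pi_k(G):G\text{ is $K_t$-minor-free}\}\le16^t\,t^{O(1)}$$
for all $t\ge3$ and $k\ge2$. The lower bound does not depend on $k$. Since every pattern of length $k$ occurs in every $k$-th power, it follows that no pattern at all can be avoided on the graphs of treewidth $d$ with $2^{o(d)}$ colors.

Section~\ref{secpre} collects the known results that we need. In Section~\ref{secgood} we define good cliques in a universal graph of treewidth $d$, and show that every coloring with few colors has one. In Section~\ref{secpower} we use a good clique to build powers of any exponent. Section~\ref{secminor} contains the upper bound, and the last section discusses the remaining gaps.

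The idea of the lower bound is the following. In the universal graph, any edge of a walk can be replaced by a detour through deeper vertices. If there are few colors, then there is a region in which detours allow a single edge to read the same word as any given walk. We cannot go $k$ times around one cycle, since a path has to move to a fresh copy of the cycle after each turn, and these moves are all different. However, each turn can make one of the moves and imitate the $k-1$ others. All the turns then read the same word. This argument is self-contained. The upper bound uses the structure theorem, and builds on the partitions of Illingworth, Scott and Wood \cite{ISW} and on their use for centered colorings by Hodor, La, Micek and Rambaud \cite{HLMR}.

\section{Preliminaries}\label{secpre}

All graphs are simple, and they are finite except for the graph $U$ of Sections~\ref{secgood} and~\ref{secpower}. A sequence of colored vertices \emph{reads} the word formed by its colors. In a \emph{lazy walk}, consecutive vertices are equal or adjacent. We use the following form of Thue's theorem.

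\begin{theorem}[\cite{KP}, see also \cite{DEJWW,Wood}]\label{pathcol}
There is a map $\alpha:\mathbb N\to\{1,2,3,4\}$ with the following property. If $i_1,\ldots,i_{2n}\in\mathbb N$ satisfy $|i_j-i_{j+1}|\le1$ for all $j$ and $\alpha(i_1)\ldots\alpha(i_{2n})$ is a square, then $i_j=i_{j+n}$ for all $j\le n$.
\end{theorem}

The \emph{adhesion sets} of a tree-decomposition $(T,(W_x)_{x\in V(T)})$ are the sets $W_x\cap W_y$ with $xy\in E(T)$. A \emph{layering} of a graph is a map from its vertices to $\mathbb N$ whose values on adjacent vertices differ by at most $1$. Its fibers are the \emph{layers}. A graph has \emph{layered treewidth} at most $h$ if it has a tree-decomposition and a layering such that each bag has at most $h$ vertices in each layer. For $X\subseteq V(G)$, the \emph{torso} $G\langle X\rangle$ is the graph on $X$ in which two vertices are adjacent if $G$ has a path between them with no inner vertex in $X$.

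The next statement is the structure theorem of Robertson and Seymour \cite{RS16}, in the layered form due to Dujmovi\'c, Morin and Wood \cite{DMW}. They bound the layered treewidth of an almost-embeddable graph without apices by a polynomial in the genus and in the number and width of the vortices. Gorsky, Seweryn and Wiederrecht \cite{GSW} bound these parameters, the number of apices and the adhesion by polynomials in $t$.

\begin{theorem}[\cite{RS16,DMW,GSW}]\label{structure}
For every $t$ there is a positive integer $h=t^{O(1)}$ such that every $K_t$-minor-free graph $G$ has a tree-decomposition $(T,(W_x))$ with the following properties. Every adhesion set has size at most $h$, and every bag $W_x$ contains a set $A_x$ of at most $h$ vertices such that $G\langle W_x\rangle-A_x$ has layered treewidth at most $h$.
\end{theorem}

We also need two standard facts on trees (see \cite{ISW,HLMR}).

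\begin{lemma}\label{trees}
Let $T$ be a tree.
\begin{enumerate}
\item If a family of subtrees of $T$ has no $r+1$ pairwise disjoint members, then some set of at most $r$ nodes meets all its members.
\item Every set of $r\ge1$ nodes is contained in a set $M$ of at most $2r$ nodes such that each component of $T-M$ has at most two neighbors in $M$.
\end{enumerate}
\end{lemma}

\section{Good cliques}\label{secgood}

Fix $d\ge4$. We build an infinite rooted tree in which every node has a \emph{bag}. The bag of the root contains only the root. For every node $x$ and every subset $Q$ of its bag with $|Q|\le d$, the node $x$ has one child $z$, whose bag is $Q\cup\{z\}$. Let $U$ be the graph on the nodes of this tree in which two nodes are adjacent if they lie in a common bag. If $x$ is a proper ancestor of $z$, we say that $x$ is \emph{above} $z$ and that $z$ is \emph{below} $x$. Of two adjacent vertices, one is above the other and belongs to its bag. Hence every nonempty clique lies in the bag of its lowest vertex.

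For a clique $Q$, let $N(Q)$ be the set of vertices that are below and adjacent to all vertices of $Q$. In particular $N(\emptyset)=V(U)$. By construction, $N(Q)$ is nonempty whenever $|Q|\le d$. If $Z$ is a clique in $N(Q)$, then $Q\cup Z$ is a clique and $N(Q\cup Z)\subseteq N(Q)$.

A walk of $U$ is \emph{admissible} if between any two visits to a vertex $z$ it visits a vertex above $z$. Such a walk becomes a path once the branches of the tree are duplicated.

\begin{lemma}\label{lifting}
Suppose that in every $q$-coloring of $U$ some admissible walk reads a $k$-th power. Then there is a finite graph $G$ of treewidth at most $d$ with $\pi_k(G)>q$.
\end{lemma}
\begin{proof}
By compactness, there is a finite set $\mathcal W$ of admissible walks such that in every $q$-coloring of $U$ one of them reads a $k$-th power. Choose $r$ such that each walk of $\mathcal W$ has at most $r$ terms, all of depth at most $r$. Let $\nu$ be the number of nodes of depth at most $r$.

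Let $G_m$ be obtained by the same construction as $U$, stopped at depth $r$, with $m$ copies of every child. Its vertices are the pairs $(z,\sigma)$, where $z$ is a node of depth at most $r$ and $\sigma$ is a sequence over $\{1,\ldots,m\}$ whose length is the depth of $z$. Two vertices $(x,\tau)$ and $(z,\sigma)$ are adjacent if $xz\in E(U)$ and one of $\tau,\sigma$ is a prefix of the other. The bags show that $G_m$ has treewidth at most $d$.

Take $m=rq^{\nu}$ and consider a $q$-coloring of $G_m$. We prune the tree from the leaves to the root, so that in each pruned subtree the color of $(z,\sigma)$ depends only on $z$. Such a subtree has at most $q^\nu$ possible colorings, so among the $m$ copies of each child we can keep $r$ whose pruned subtrees are colored identically. We end with a copy of $G_r$ in which the color of $(z,\sigma)$ depends only on $z$. Some walk $z_1\ldots z_n$ of $\mathcal W$ reads a $k$-th power under these colors.

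We lift this walk to $G_r$. Let $\sigma_1$ consist of $1$'s. If $z_i$ is above $z_{i-1}$, let $\sigma_i$ be the prefix of $\sigma_{i-1}$ of the right length. Otherwise, extend $\sigma_{i-1}$ to the right length with entries equal to $i$. Then $(z_1,\sigma_1)\ldots(z_n,\sigma_n)$ is a walk of $G_r$. If $z_i=z_j$ with $i<j$, then the walk visits a vertex above $z_i$ in between, so the last entry of $\sigma_j$ is larger than $i$. All entries of $\sigma_i$ are at most $i$, so $\sigma_i\ne\sigma_j$. The lifted walk is therefore a path, and it reads a $k$-th power.
\end{proof}

From now on, $c$ is a coloring of $U$ with finitely many colors, and $\Gamma(Q)$ is the set of colors that appear on $N(Q)$. An \emph{edge} is an ordered pair of adjacent vertices, which we also view as a walk and as a clique.

A \emph{padding} of a walk is obtained by applying the following operation any number of times: insert a vertex $z\in N(\{x,y\})$ between two consecutive terms $x$ and $y$. Both neighbors of the new term are above it, so every padding of an admissible walk is admissible. For a walk $W$ with at least one edge, let $L(W)$ be the set of words read by the paddings of $W$ with their first and last terms removed. For every edge $(x,y)$, the set $L(x,y)$ contains the empty word, and
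\begin{equation}\label{split}
L(x,z)\,c(z)\,L(z,y)\subseteq L(x,y)\qquad\text{for all }z\in N(\{x,y\})\,.
\end{equation}

Let $B$ be a clique and $f$ be an edge in $N(B)$. A color $a\in\Gamma(B)$ is \emph{blocked at $f$} if there are edges $e$ and $e'$ in $N(B)$ such that
$$\bigl(L(e)\,a\,L(e')\bigr)\cap L(f)=\emptyset\,.$$
We call $(e,e')$ a \emph{witness} for $a$. Note that the ends of these edges lie in $N(B)$, but their paddings may leave $N(B)$. Let $D_B(f)$ be the set of colors blocked at $f$, and let $m(B)$ be the maximum of $|D_B(f)|$ over the edges $f$ in $N(B)$, or $0$ if there is no such edge. If $B\subseteq B'$ and $f$ is in $N(B')$, then $D_{B'}(f)\subseteq D_B(f)$. Hence $m(B')\le m(B)$. Moreover,
\begin{equation}\label{notinpalette}
D_B(f)\cap\Gamma(f)=\emptyset\,,
\end{equation}
because a color $a\in\Gamma(f)$, seen as a word, belongs to both $L(f)$ and $L(e)\,a\,L(e')$.

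A clique $B$ is \emph{good} if $|B|\le d-4$, $m(B)=0$, and $\Gamma(B\cup e)\cap\Gamma(B\cup f)\neq\emptyset$ for all edges $e,f$ in $N(B)$. Below a good clique, every edge can imitate every walk.

\begin{lemma}\label{imitate}
Let $B$ be a good clique, $f$ be an edge in $N(B)$ and $W=w_0\ldots w_n$ be a walk in $N(B)$ with $n\ge1$. Then $L(W)\cap L(f)\ne\emptyset$.
\end{lemma}
\begin{proof}
We use induction on $n$. If $n=1$, both sets contain the empty word. Let $n\ge2$ and write $f=(x,y)$. Since $B$ is good, there are vertices $z\in N(B\cup\{w_1,w_2\})$ and $z'\in N(B\cup f)$ of the same color $b$. The color $c(w_1)$ is not blocked at $(x,z')$, so there is a word
$$u\in\bigl(L(w_0,w_1)\,c(w_1)\,L(w_1,z)\bigr)\cap L(x,z')\,.$$
By induction, there is a word $v\in L(zw_2\ldots w_n)\cap L(z',y)$. By \eqref{split}, the word $ubv$ belongs to $L(W)$ and to $L(f)$.
\end{proof}

\subsection{Existence of good cliques}

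We now enlarge a clique until no color is blocked. Call a clique $B$ \emph{stable} if $|B|\le d-4$ and
$$|\Gamma(B)\setminus\Gamma(B\cup e)|\le\tfrac2{11}\,|\Gamma(B\cup Z)|$$
for every edge $e$ in $N(B)$ and every clique $Z$ in $N(B)$ with $|Z|\le4$. The key point is that below a stable clique, most of the colors blocked at two nested edges are blocked at a single deeper edge.

\begin{lemma}\label{halving}
If $B$ is stable and $m(B)\ge1$, then $m(B\cup f)<m(B)/2$ for some edge $f$ in $N(B)$.
\end{lemma}
\begin{proof}
Let $f_1=(x_1,y_1)$ be an edge in $N(B)$ such that $D_1=D_B(f_1)$ has size $m(B)$. Let $f_2=(x_2,y_2)$ be any edge in $N(B\cup f_1)$, and let $D_2=D_{B\cup f_1}(f_2)$. We must show that $|D_2|<m(B)/2$. Since $D_2\subseteq\Gamma(f_1)$, the sets $D_1$ and $D_2$ are disjoint by \eqref{notinpalette}. For $i\in\{1,2\}$ and $a\in D_i$, fix a witness $(e_a,e'_a)$ showing that $a$ is blocked at $f_i$. All these edges lie in $N(B)$.

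By stability, a uniformly random color of $\Gamma(B\cup f_1\cup f_2)$ belongs to a given set $\Gamma(B\cup e_a)$ with probability at least $9/11$. Hence there is a vertex $x\in N(B\cup f_1\cup f_2)$ such that $c(x)\in\Gamma(B\cup e_a)$ for at least $9/11$ of the colors $a\in D_1\cup D_2$. We keep only these colors. In the same way, there is a vertex $y\in N(B\cup\{x,y_1,y_2\})$ such that $c(y)\in\Gamma(B\cup e'_a)$ for at least $9/11$ of the remaining colors, and again we keep only those.

We claim that every color $a$ that we kept is blocked at $(x,y)$. Say $a\in D_i$, $e_a=(p,r)$ and $e'_a=(p',r')$. Choose $z\in N(B\cup e_a)$ of color $c(x)$ and $z'\in N(B\cup e'_a)$ of color $c(y)$. Suppose that some word $w$ belongs to
$$\bigl(L(z,r)\,a\,L(p',z')\bigr)\cap L(x,y)\,.$$
By \eqref{split}, the word $c(x)\,w\,c(y)$ belongs to $L(e_a)\,a\,L(e'_a)$. It also belongs to $L(f_i)$, because $x_i\,x\,y\,y_i$ is a padding of $f_i$. This contradicts the choice of $(e_a,e'_a)$ and proves the claim.

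It follows that
$$m(B)\ge|D_B((x,y))|\ge\tfrac{81}{121}\bigl(m(B)+|D_2|\bigr)\,,$$
so $|D_2|\le\frac{40}{81}m(B)<m(B)/2$.
\end{proof}

\begin{lemma}\label{existence}
If $c$ uses at most $q$ colors and $12\log_2q+6\le d$, then there is a good clique.
\end{lemma}
\begin{proof}
Start with $B=\emptyset$ and apply the following operations for as long as possible.
\begin{enumerate}
\item If some clique $Z$ in $N(B)$ with $|Z|\le4$ satisfies $|\Gamma(B\cup Z)|<2^{-|Z|/10}|\Gamma(B)|$, add $Z$ to $B$.
\item If there is no such clique and $m(B)\ge1$, add to $B$ the edge given by Lemma~\ref{halving}.
\end{enumerate}
The second operation is legitimate when $|B|\le d-4$. Indeed, $B$ is then stable, since $(1-2^{-2/10})\,2^{4/10}<0.171<2/11$.

The numbers $|\Gamma(B)|$ and $m(B)$ are at most $q$ at the start, and they never increase. If $|B|\le d-4$ before an operation, then $|B|\le d$ after it, so $|\Gamma(B)|\ge1$. Up to that point, the first operation has therefore added at most $10\log_2q$ vertices in total, and the second has been applied at most $\log_2q+1$ times. By induction,
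$$|B|\le12\log_2q+2\le d-4$$
throughout the process. Every operation enlarges $B$, so the process stops. At the end $m(B)=0$, and every edge $e$ in $N(B)$ satisfies $|\Gamma(B\cup e)|\ge2^{-2/10}|\Gamma(B)|>|\Gamma(B)|/2$. Any two of these sets intersect, so $B$ is good.
\end{proof}

\section{The construction of long powers}\label{secpower}

In Lemma~\ref{power} we build a cycle at the bottom of a ladder. We go $k$ times around the cycle, and at each turn we replace a different edge by a trip up the ladder. The trips make the walk admissible, and Lemma~\ref{imitate} hides them.

\begin{lemma}\label{power}
If there is a good clique, then for every $k\ge2$ some admissible walk reads a $k$-th power.
\end{lemma}
\begin{proof}
Let $B$ be good. Choose vertices $x_k,y_k,x_{k-1},y_{k-1},\ldots,x_1,y_1$ in this order, each in $N(B\cup Z)$, where $Z$ consists of the last two vertices chosen (or fewer at the start). Next choose $p_0\in N(B\cup\{x_1,y_1\})$, and then
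$$p_i\in N(B\cup\{x_1,y_1,p_0,p_{i-1}\})\qquad\text{for }i=1,\ldots,k\,.$$
This is possible since $|B|\le d-4$. Each of these vertices lies in $N(B)$ and is below all those chosen before it. For $1\le j\le k$, define the paths
\begin{align*}
W_j&=p_{j-1}\;x_1\ldots x_j\;y_j\ldots y_1\;p_j\,,\\
R_j&=p_0\ldots p_{j-1}\;x_1\ldots x_j\;y_j\ldots y_1\;p_j\ldots p_k\,.
\end{align*}
Since $p_k$ is adjacent to $p_0$, the concatenation $R=R_kR_{k-1}\ldots R_1$ is a walk.

Let us check that $R$ is admissible. Two consecutive visits to a vertex take place in $R_{j+1}$ and in $R_j$, for some $j$.
\begin{itemize}
\item If the vertex is $x_i$, then $i\le j$. After it, $R_{j+1}$ visits $x_{j+1}$, which is above $x_i$.
\item If the vertex is $y_i$, then $i\le j$. Before it, $R_j$ visits $x_j$, which is above $y_i$.
\item If the vertex is $p_i$ with $i\le j$, then $R_{j+1}$ visits $x_1$ after it. If it is $p_i$ with $i>j$, then $R_j$ visits $x_1$ before it. In both cases $x_1$ is above $p_i$.
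\end{itemize}

By Lemma~\ref{imitate}, for every $j$ there is a word $u_j\in L(W_j)\cap L(p_{j-1},p_j)$. Inside $R_j$, pad $W_j$ so that its inner terms read $u_j$, and for each $i\ne j$ pad the edge $(p_{i-1},p_i)$ so that its inner terms read $u_i$. Then every $R_j$ reads the same word
$$u=c(p_0)\,u_1\,c(p_1)\,u_2\ldots u_k\,c(p_k)\,.$$
The resulting padding of $R$ is admissible and reads $u^k$.
\end{proof}

\begin{theorem}\label{lower}
For all $k\ge2$ and $d\ge1$, there is a graph $G$ of treewidth at most $d$ with
$$\pi_k(G)>2^{(d-6)/12}\,.$$
If $d\ge14$, there is also such a graph with $\pi_k(G)>d+1$.
\end{theorem}
\begin{proof}
The first statement is trivial for $d<6$. Otherwise, apply Lemmas~\ref{existence}, \ref{power} and~\ref{lifting} with $q=\lfloor2^{(d-6)/12}\rfloor$.

For the second statement, suppose that $c$ uses at most $d+1$ colors and that no admissible walk reads a $k$-th power. By Lemmas~\ref{lifting} and~\ref{power}, it is enough to find a good clique.

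We first show that $|\Gamma(Q)|\ge d+1-|Q|$ for every clique $Q$ with $|Q|\le d$, by the usual argument on monochromatic paths. This is clear if $|Q|=d$. If $|Q|<d$, take $z_1\in N(Q)$ and, for as long as possible, choose $z_{i+1}\in N(Q\cup\{z_i\})$ with the color of $z_1$. These vertices form a monochromatic path, so the process stops at some vertex $z$. Then $c(z)\in\Gamma(Q)\setminus\Gamma(Q\cup\{z\})$, and we conclude by downward induction on $|Q|$.

Thus $\Gamma(e)$ misses at most $2$ colors for every edge $e$, and $|\Gamma(Z)|\ge d-3\ge11$ for every clique $Z$ with $|Z|\le4$. Hence $\emptyset$ is stable, and $m(\emptyset)\le2$ by \eqref{notinpalette}. By Lemma~\ref{halving}, there is a clique $B$ with $|B|\le2$ and $m(B)=0$. For every edge $e$ in $N(B)$ we have $|\Gamma(B\cup e)|\ge d-3>(d+1)/2$, so $B$ is good.
\end{proof}

\section{Coloring \boldmath$K_t$-minor-free graphs}\label{secminor}

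In this section $t\ge3$. We use two partitions, each of which costs a factor $4^{t-1}$. The first confines a repetition to a few bags of the decomposition of Theorem~\ref{structure}, and the second deals with a single bag. The constant $h$ then enters the number of colors only polynomially.

Let $G$ be a graph and $X\subseteq V(G)$. An \emph{elimination sequence} of $X$ is a partition of $X$ into nonempty \emph{parts} $Z_1,Z_2,\ldots$ such that each $Z_j$ lies in a single component $C_j$ of $G-(Z_1\cup\cdots\cup Z_{j-1})$. It has \emph{width} at most $w$ if every $C_j$ has neighbors in at most $w$ of the parts $Z_1,\ldots,Z_{j-1}$. The \emph{trace} on $X$ of a path of $G$ is the subsequence formed by its vertices in $X$.

The next lemma is the layering argument of \cite{KP,DEJWW}. We include the proof because we need to know which part is repeated.

\begin{lemma}\label{top}
Given an elimination sequence of $X$ of width at most $w$, there is a coloring $\beta$ of $X$ with at most $4^w$ colors that has the following property. Let $k\ge2$, let $P$ be a path of $G$ whose trace $v_1\ldots v_{kn}$ on $X$ reads a $k$-th power, and let $Z_j$ be the first part in the sequence that meets $P$. Then $P$ lies in $C_j$, and for all $i\le(k-1)n$ we have $v_i\in Z_j$ if and only if $v_{i+n}\in Z_j$.
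\end{lemma}
\begin{proof}
The path $P$ meets $Z_j$ and avoids the earlier parts, so it lies in $C_j$. For the rest, it is enough to treat $k=2$. Indeed, that case shows that any two consecutive blocks of length $n$ have the same first part, and meet it at the same positions.

Let $H$ be the graph on the indices of the parts in which $i<j$ are adjacent if $C_j$ has a neighbor in $Z_i$. If $i<i'<j$ and both $i$ and $i'$ are adjacent to $j$, then $C_j\subseteq C_{i'}$, so $i$ is adjacent to $i'$. Thus the smaller neighbors of each vertex of $H$ form a clique of size at most $w$. Moreover, the parts containing the successive vertices of a trace form a lazy walk of $H$. So it suffices to prove the following claim, and to give each vertex of $X$ the color of its part.

\smallskip
\emph{If the smaller neighbors of each vertex of an ordered graph $H$ form a clique of size at most $w$, then $H$ has a $4^w$-coloring such that every lazy walk that reads a square visits its smallest vertex at the same positions in both halves.}
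\smallskip

We use induction on $w$. For $w=0$, lazy walks are constant. Let $w\ge1$. We may assume that $H$ is connected. No inner vertex of an induced path is larger than both of its neighbors on the path. In particular, an induced path that starts at its smallest vertex is increasing. Let $\lambda(v)$ be the distance from the smallest vertex of $H$ to $v$. Shortest paths are induced, so
\begin{equation}\label{monotone}
\text{if $uv\in E(H)$ and $\lambda(u)<\lambda(v)$, then $u<v$.}
\end{equation}
Hence each layer of $\lambda$ induces a graph that satisfies the hypothesis with $w-1$. Color each vertex $v$ with $\alpha(\lambda(v))$ and with the color given by induction in its layer.

Consider a lazy walk that reads a square. By Theorem~\ref{pathcol}, corresponding terms of the two halves lie in the same layer. Let $v$ be the smallest vertex of the walk. Every other vertex of the walk is reached from $v$ by an increasing path, so by \eqref{monotone} the minimum of $\lambda$ on the walk is $\lambda(v)$. Delete all terms outside the layer of $v$. Suppose that two consecutive remaining terms are distinct and nonadjacent. Then they are joined by an induced path on whose inner vertices $\lambda$ is larger. By \eqref{monotone}, the largest vertex of this path is an inner one, which is impossible. So the remaining terms form a lazy walk in the layer of $v$. It reads a square, and we conclude by induction.
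\end{proof}

We now treat a single bag. The construction below adapts that of Illingworth, Scott and Wood \cite{ISW}. The difference is that we partition only $X$, whose torso need not be $K_t$-minor-free.

\begin{lemma}\label{onebag}
Let $G$ be $K_t$-minor-free, and let $X\subseteq V(G)$ be such that $G\langle X\rangle$ has layered treewidth at most $h$. Then $X$ has a coloring with $4^t$ colors in which no trace of a path of $G$ reads a $(th)$-th power. It also has a coloring with $4^t\,th$ colors in which no such trace reads a square.
\end{lemma}
\begin{proof}
Fix a tree-decomposition and a layering $\lambda$ of $G\langle X\rangle$ such that each bag has at most $h$ vertices in each layer. We build an elimination sequence of $X$ of width at most $t-1$ in which each part is covered by at most $t-2$ bags. We maintain the following invariant for every component $C$ that meets $X$ in the graph obtained by deleting the parts built so far.

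\smallskip
\emph{The parts $Y_1,\ldots,Y_r$ with a neighbor in $C$ satisfy $r\le t-1$, and they are contained in pairwise disjoint connected sets $V_1,\ldots,V_r$ that avoid $C$.}
\smallskip

Take such a component $C$. If $r\le t-2$, let the next part consist of one vertex of $C\cap X$. The invariant is clearly preserved.

Suppose that $r=t-1$. Let $\mathcal F$ be the family of connected subgraphs of $C$ that meet $X$ and have a neighbor in each $Y_i$. It has no $t-1$ pairwise disjoint members, since together with the sets $V_i$ they would give a $K_{t-1,t-1}$ minor, hence a $K_t$ minor. For $F\in\mathcal F$, the set $V(F)\cap X$ is connected in $G\langle X\rangle$, so the bags that meet it form a subtree. If two members intersect, then they contain vertices of $X$ that are equal or adjacent in $G\langle X\rangle$, so their subtrees intersect. By Lemma~\ref{trees}, the union of some $t-2$ bags meets every member of $\mathcal F$. Let $Y$ be an inclusion-minimal subset of this union that meets every member. Then $Y\subseteq C\cap X$, and $Y$ is nonempty because $C\in\mathcal F$. We take $Y$ as the next part.

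Let $C'$ be a component of $C-Y$ that meets $X$. Since $C'\notin\mathcal F$, it has no neighbor in some $Y_i$. By minimality, for every $y\in Y$ some member of $\mathcal F$ meets $Y$ only in $y$. This member contains a path from $y$ to a vertex with a neighbor in $Y_i$. Apart from $y$, such a path lies in a component of $C-Y$ that has a neighbor in $Y_i$, so it avoids $C'$. Adding all these paths to $V_i$ gives a connected set that contains $Y$ and avoids $C'$ and the other sets $V_j$. The invariant thus holds for $C'$, with $Y$ in place of $Y_i$.

Let $\beta$ be given by Lemma~\ref{top} for this sequence, and color $v\in X$ with $(\beta(v),\alpha(\lambda(v)))$. This uses at most $4^t$ colors. Suppose that a trace $v_1\ldots v_{kn}$ reads a $k$-th power, where $k\ge2$. A trace is a path of $G\langle X\rangle$, so Theorem~\ref{pathcol} gives $\lambda(v_i)=\lambda(v_{i+n})$ for all $i\le(k-1)n$. By Lemma~\ref{top}, there is then an index $i\le n$ such that the $k$ distinct vertices $v_i,v_{i+n},\ldots,v_{i+(k-1)n}$ lie in the same part and in the same layer. A part has fewer than $th$ vertices in each layer, so $k<th$.

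For the second coloring, add a coordinate in $\{1,\ldots,th\}$ that is injective on each intersection of a part with a layer. The same argument with $k=2$ shows that no trace reads a square.
\end{proof}

For the other partition we need parts that contain whole bags. We then lose the connected sets $V_i$, but each component has few neighbors, and a counting argument can replace them.

\begin{lemma}\label{fewbags}
Let $G$ be $K_t$-minor-free and let $(T,(W_x))$ be a tree-decomposition of $G$ whose adhesion sets have size at most $h$, where $h\ge1$. Then $V(G)$ has an elimination sequence of width at most $t-1$ in which each part $Z_j$ is the intersection of $V(C_j)$ with the union of at most $4t^2h^2$ bags.
\end{lemma}
\begin{proof}
We build the parts one at a time. We maintain the invariant that every component of the remaining graph has neighbors in at most $t-1$ parts, and at most $2h$ neighbors in each of them. Let $C$ be such a component. If it has neighbors in at most $t-2$ parts, let $M$ consist of one node of $T$ whose bag meets $C$.

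Otherwise, let $\mathcal F$ be the family of connected subgraphs of $C$ that have a neighbor in each of the $t-1$ parts. Let $S$ be the set of neighbors of $C$, so that $|S|\le2th$. We claim that $\mathcal F$ has at most $\binom{|S|}2\le2t^2h^2$ pairwise disjoint members. Contract each member of a disjoint subfamily to a vertex, and consider these vertices one after the other. The current vertex has at least $t-1$ neighbors in $S$. They are not pairwise adjacent, since there is no $K_t$ minor. Contracting the vertex into a suitable neighbor therefore creates a new edge inside $S$. This can happen at most $\binom{|S|}2$ times, which proves the claim. By Lemma~\ref{trees}, there is a set $M$ of at most $4t^2h^2$ nodes whose bags together meet every member of $\mathcal F$, and such that each component of $T-M$ has at most two neighbors in $M$.

In both cases, the next part is $Z=V(C)\cap\bigcup_{x\in M}W_x$, which is nonempty. Let $C'$ be a component of $C-Z$. By the choice of $M$, it has neighbors in at most $t-2$ of the earlier parts. The bags that meet $C'$ all belong to one component of $T-M$, so the neighbors of $C'$ in $Z$ lie in at most two adhesion sets. Hence the invariant is preserved.
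\end{proof}

\begin{theorem}\label{upper}
Let $t\ge3$, let $h=t^{O(1)}$ be as in Theorem~\ref{structure}, and let $s=16t^4h^5$. Every $K_t$-minor-free graph $G$ satisfies
$$\pi(G)\le4^{t-1}\bigl(s+4^t\,th\bigr)\le16^t\,t^{O(1)}\,,$$
and $\pi_k(G)\le4^{2t-1}$ for $k=(s+1)th$.
\end{theorem}
\begin{proof}
Take the tree-decomposition and the sets $A_x$ of Theorem~\ref{structure}. Take the elimination sequence of Lemma~\ref{fewbags}, and the coloring $\beta$ with $4^{t-1}$ colors that Lemma~\ref{top} gives for it. We add a second coordinate to $\beta$, defined separately on each part.

Consider a part $Z=V(C)\cap\bigcup_{x\in M}W_x$, where $C$ is the corresponding component and $|M|\le4t^2h^2$. Call a vertex of $C$ \emph{special} if it belongs to $A_x$ for some $x\in M$, or to the adhesion set of the first edge on the path of $T$ from $x$ to $x'$, for some distinct $x,x'\in M$. The special vertices lie in $Z$, and there are at most $h|M|^2\le s$ of them. Let $G'$ be $C$ without its special vertices, and for $x\in M$ let $X_x=V(G')\cap W_x$. These sets cover the nonspecial vertices of $Z$. An adhesion set separates the bags on its two sides, so the sets $X_x$ are disjoint and no path of $G'$ meets two of them. Moreover, $G'\langle X_x\rangle$ is a subgraph of $G\langle W_x\rangle-A_x$. Hence Lemma~\ref{onebag} applies to $G'$ and $X_x$.

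To bound $\pi(G)$, color each $X_x$ with the second coloring of Lemma~\ref{onebag}, using one common set of $4^t\,th$ colors. Give distinct colors from a set of $s$ further colors to the special vertices of $Z$. Suppose that a path $P$ reads a square, and let $Z$ be the first part that meets $P$. By Lemma~\ref{top}, $P$ lies in $C$ and its trace on $Z$ reads a square. The color of a special vertex appears only once in $Z$, so $P$ has no special vertex. Thus $P$ is a path of $G'$, and its trace on $Z$ is its trace on a single set $X_x$. This contradicts Lemma~\ref{onebag}.

To bound $\pi_k(G)$, use instead the first coloring of Lemma~\ref{onebag}, and give the special vertices any of its $4^t$ colors. Suppose that a path $P$ reads a $k$-th power, and define $Z$ as before. By Lemma~\ref{top}, $P$ lies in $C$ and its $k$ blocks meet $Z$ at the same positions. At most $s$ blocks contain a special vertex, so some $th$ consecutive blocks contain none. They form a path of $G'$ whose trace on some $X_x$ reads a $(th)$-th power, which again contradicts Lemma~\ref{onebag}.
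\end{proof}

Graphs of treewidth at most $t-2$ have no $K_t$ minor. Theorems~\ref{lower} and~\ref{upper}, together with the bound of \cite{KP}, therefore give our main result.

\begin{corollary}
Let $t\ge3$ and $d\ge1$. For every $k\ge2$, the maximum of $\pi_k$ over the $K_t$-minor-free graphs lies between $2^{(t-8)/12}$ and $16^t\,t^{O(1)}$. The rhythm threshold of these graphs lies between $2^{(t-8)/12}$ and $16^t$, and that of the graphs of treewidth at most $d$ lies between $2^{(d-6)/12}$ and $4^d$.
\end{corollary}

\section{Improving the bases}

We did not try to optimize the bases of the exponentials. The base $2^{1/12}$ comes from the stability required in Lemma~\ref{halving}, and the base $16$ from applying Lemma~\ref{top} twice. We do not know the correct base for treewidth, nor whether it is the same for squares and for the threshold. The bound $16^t$ on the threshold holds for any value of $h$, so it does not rely on \cite{GSW}.

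The construction of Section~\ref{secpower} uses cliques of size five, so it says nothing about planar graphs. Our results leave open whether their rhythm threshold is $4$.

Finally, Wood proved that every graph $G$ has a nonrepetitively $5$-colorable subdivision with $O(\log\pi(G))$ division vertices per edge \cite{Wood}. By Theorem~\ref{upper}, $O(t)$ division vertices per edge thus suffice for $K_t$-minor-free graphs. Our lower bound does not directly show that this is optimal, because division vertices can carry information about their edge. This would require a version of Theorem~\ref{lower} for colorings of oriented edges.

\begin{thebibliography}{99}

\bibitem{ACKKR}
M.~O. Albertson, G.~G. Chappell, H.~A. Kierstead, A.~K\"undgen, and R.~Ramamurthi.
\newblock Coloring with no 2-colored $P_4$'s.
\newblock {\em Electronic Journal of Combinatorics}, 11:R26, 2004.

\bibitem{AG}
N.~Alon and J.~Grytczuk.
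\newblock Breaking the rhythm on graphs.
\newblock {\em Discrete Mathematics}, 308(8):1375--1380, 2008.

\bibitem{AGHR}
N.~Alon, J.~Grytczuk, M.~Ha{\l}uszczak, and O.~Riordan.
\newblock Nonrepetitive colorings of graphs.
\newblock {\em Random Structures \& Algorithms}, 21:336--346, 2002.

\bibitem{BV}
J.~Bar\'at and P.~P. Varj\'u.
\newblock On square-free vertex colorings of graphs.
\newblock {\em Studia Scientiarum Mathematicarum Hungarica}, 44(3):411--422, 2007.

\bibitem{DEJWW}
V.~Dujmovi\'c, L.~Esperet, G.~Joret, B.~Walczak, and D.~R. Wood.
\newblock Planar graphs have bounded nonrepetitive chromatic number.
\newblock {\em Advances in Combinatorics}, 2020:5, 2020.

\bibitem{DMW}
V.~Dujmovi\'c, P.~Morin, and D.~R. Wood.
\newblock Layered separators in minor-closed graph classes with applications.
\newblock {\em Journal of Combinatorial Theory, Series B}, 127:111--147, 2017.

\bibitem{GSW}
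M.~Gorsky, M.~T. Seweryn, and S.~Wiederrecht.
\newblock Polynomial bounds for the Graph Minor Structure Theorem.
\newblock arXiv:2504.02532, 2025.

\bibitem{Grytczuk}
J.~Grytczuk.
\newblock Nonrepetitive colorings of graphs---a survey.
\newblock {\em International Journal of Mathematics and Mathematical Sciences}, Article 74639, 2007.

\bibitem{HLMR}
J.~Hodor, H.~La, P.~Micek, and C.~Rambaud.
\newblock Centered colorings in minor-closed graph classes.
\newblock arXiv:2411.02122, 2024.

\bibitem{ISW}
F.~Illingworth, A.~Scott, and D.~R. Wood.
\newblock Product structure of graphs with an excluded minor.
\newblock arXiv:2104.06627.

\bibitem{KP}
A.~K\"undgen and M.~J. Pelsmajer.
\newblock Nonrepetitive colorings of graphs of bounded tree-width.
\newblock {\em Discrete Mathematics}, 308(19):4473--4478, 2008.

\bibitem{PZ}
A.~Pezarski and M.~Zmarz.
\newblock Non-repetitive 3-coloring of subdivided graphs.
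\newblock {\em Electronic Journal of Combinatorics}, 16(1), 2009.

\bibitem{RS16}
N.~Robertson and P.~D. Seymour.
\newblock Graph minors. XVI. Excluding a non-planar graph.
\newblock {\em Journal of Combinatorial Theory, Series B}, 89(1):43--76, 2003.

\bibitem{Rosenfeld}
M.~Rosenfeld.
\newblock Nonrepetitively 3-colorable subdivisions of graphs with a logarithmic number of subdivisions per edge.
\newblock arXiv preprint, 2021.

\bibitem{Thue06}
A.~Thue.
\newblock \"Uber unendliche Zeichenreihen.
\newblock {\em Norske Vid. Selsk. Skr. I. Mat. Nat. Kl. Christiania}, 7:1--22, 1906.

\bibitem{Wood}
D.~R. Wood.
\newblock Nonrepetitive graph colouring.
\newblock {\em Electronic Journal of Combinatorics}, Dynamic Survey DS24, 2021.

\end{thebibliography}

\end{document}
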